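\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Curl}{\operatorname{Curl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\D}{\mathcal D}
\newcommand{\U}{\mathbf U}
\newcommand{\B}{\mathcal B}
\newcommand{\G}{\mathcal G}
\newcommand{\bA}{\mathbb A}
\newcommand{\bB}{\mathbb B}

\title{Local well-posedness of the three dimensional Euler--Poisson equations with physical vacuum for all adiabatic indices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove local well-posedness of the Euler--Poisson equations with a physical vacuum boundary for every adiabatic index $\gamma>1$ and every smooth bounded initial domain in $\mathbb R^3$. No symmetry or compatibility condition is imposed, and the Lane--Emden stars are included. With $\alpha=1/(\gamma-1)$, the solutions have $\sigma>\alpha+4$ weighted derivatives. If $\alpha$ is an integer, all such $\sigma$ are allowed. Otherwise the problem is well posed up to $\sigma=3\alpha+4$, and no solution is more regular than that.
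\end{abstract}

\section{Introduction}
An inviscid gaseous star moving under its own gravity is modelled by the free boundary problem
\begin{equation}\label{ep}
\begin{aligned}
\rho_t+\Div(\rho u)&=0&&\text{in }\Omega(t),\\
\rho(u_t+u\cdot\nabla u)+\nabla P(\rho)&=\rho\nabla\phi,\quad \phi=|\cdot|^{-1}*\rho&&\text{in }\Omega(t),\\
\rho=0,\quad \nu(\Gamma(t))&=u\cdot n&&\text{on }\Gamma(t),\\
(\rho,u)&=(\rho_0,u_0)&&\text{in }\Omega(0).
\end{aligned}
\end{equation}
Here $\Omega(t)\subset\mathbb R^3$ is the bounded open set where $\rho>0$. Its boundary $\Gamma(t)$ has outer normal $n$ and normal velocity $\nu(\Gamma(t))$. We assume throughout that
\begin{equation}\label{eos}
P(\rho)=\rho^\gamma\mathsf p(\rho^{\gamma-1}),\quad \gamma>1,\quad 0<\mathsf p\in C^\infty([0,\infty)),\quad \rho P'\ge P .
\end{equation}
This covers all polytropes ($\mathsf p=1$) and the white dwarf law. We write $\alpha=1/(\gamma-1)$. The boundary is a physical vacuum if
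\begin{equation}\label{pv}
-\infty<\partial_n\rho_0^{\gamma-1}<0\quad\text{on }\Gamma(0).
\end{equation}

Without gravity, local well-posedness under \eqref{pv} is due to Coutand and Shkoller \cite{CS} and to Jang and Masmoudi \cite{JM}. Ifrim and Tataru \cite{IT} later gave a low regularity theory for all $\gamma>1$. With gravity, Gu and Lei \cite{GL} treated $1<\gamma<3$ on the domain $\mathbb T^2\times(0,1)$.

The gravitational force is of lower order, but it is singular at the boundary. If $d$ is a smooth defining function of the domain, then $\rho$ behaves like $d^\alpha$, so $\phi$ contains a term like $d^{\alpha+2}$. Unless $\alpha\in\mathbb N$, this limits the regularity of every solution, while the energy method needs a certain minimum of regularity. In the scale used below the limit is $3\alpha+4$ derivatives and the minimum is anything above $\alpha+4$. There is always room between the two, although for $\gamma>4$ no integer lies there.

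Let $\mathcal A$ be the class of functions that are smooth in the domain and remain bounded after applying any number of smooth vector fields tangent to its boundary. Let $\mathcal S^b=C^\infty+d^b\mathcal A$, where $C^\infty$ means smooth up to the boundary. Our main result in Eulerian variables is the following.

\begin{theorem}[Local well-posedness]\label{t1}
Let $\gamma>1$ and let $\Omega(0)$ be a bounded open set with smooth boundary. Suppose that $\rho_0^{\gamma-1},u_0\in\mathcal S^{\alpha+2}$, that $\rho_0$ is positive in $\Omega(0)$ and zero on $\Gamma(0)$, and that \eqref{pv} holds. Then \eqref{ep} has a solution on some interval $[0,T]$, with $u$ and $\rho^{\gamma-1}$ of class $C^1$ up to $\Gamma(t)$, and \eqref{pv} persists. It is unique among solutions with bounded density whose velocity extends to a Lipschitz field on $[0,T]\times\mathbb R^3$.
\end{theorem}

The class $\mathcal S^{\alpha+2}$ contains all smooth data. It also contains the Lane--Emden stars of finite radius, and their perturbations by smooth diffeomorphisms, smooth positive factors and smooth velocities.

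Theorem \ref{t1} follows from a sharp Lagrangian statement. The flow map $\eta$, the velocity $v$, the Cauchy invariant $\omega_0$ and Lipschitz solutions are defined in Section \ref{s2}. The weighted Besov spaces $\B^\sigma_q$, the energy norm $\|\cdot\|_0$ and the control quantity $m$ are defined in Section \ref{s3}. For $\sigma>\alpha+4$ and $1\le q\le\infty$, call $(\sigma,q)$ \emph{admissible} if
\[
\alpha\in\mathbb N,\qquad\text{or}\qquad \sigma<3\alpha+4,\qquad\text{or}\qquad(\sigma,q)=(3\alpha+4,\infty).
\]

\begin{theorem}\label{t2}
Let $\gamma>1$, and write $\U=(\eta,v,\omega_0)$.
\begin{enumerate}
\item[(i)] Two Lipschitz solutions of \eqref{lag} on $[0,T]$ satisfy $\sup_t\|\U-\tilde\U\|_0\le C\|\U(0)-\tilde\U(0)\|_0$. The constant depends on the solutions only through their Lipschitz and bi-Lipschitz bounds.
\item[(ii)] Let $(\sigma,q)$ be admissible and $\U_0\in\B^\sigma_q$, with $\eta_0$ bi-Lipschitz and orientation preserving. Then there is a Lipschitz solution with data $\U_0$ that is bounded in $\B^\sigma_q$ on $[0,T]$. The time $T>0$ depends only on bounds for $\|\U_0\|_{\B^\sigma_q}$ and $m(\eta_0,v_0)$.
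\item[(iii)] The solution continues in $\B^\sigma_q$ as long as $m(\eta,v)$ stays bounded.
\item[(iv)] If $q<\infty$, the solution lies in $C([0,T];\B^\sigma_q)$ and depends continuously on $\U_0$ in this space, for any $T$ less than its lifespan.
\end{enumerate}
\end{theorem}

\begin{theorem}[Optimality]\label{t3}
If $\sigma>\alpha+4$ and $(\sigma,q)$ is not admissible, then no Lipschitz solution of \eqref{lag} is bounded in $\B^\sigma_q$ on an interval $[0,T]$ with $T>0$.
\end{theorem}

Thus smooth data give solutions that are smooth up to the boundary if and only if $\alpha\in\mathbb N$. The exponent $\alpha+4$ is the Sobolev threshold for $Dv\in L^\infty$ in our scale, and we claim no existence at or below it. As is usual in Lagrangian coordinates, $\omega_0$ is assumed one derivative smoother than $Dv_0$. Our spaces count tangential and normal derivatives differently from the energy in \cite{GL}, and we do not claim that they contain all the rough data considered there.

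The proof has three steps. Firstly, we make the stress an independent unknown and add to its evolution a multiple of the defect in the Cauchy invariant. The new system is coercive, so no div--curl estimate for the flow is needed. A regularization turns it into an ordinary differential equation.

Secondly, we replace the force by a reflection in a boundary layer of width $\lambda^{-2}$. An integration by parts in time gains one derivative on it. The error at order $N$ is then $\lambda^{N-3\alpha-4}$, and the error at order zero is $\lambda^{-3\alpha-4}$.

Lastly, we sum over dyadic $\lambda$. This yields the fractional regularity.

Several ideas come from earlier work. The weighted norms, in which each normal derivative raises the weight by one, are those of \cite{JM}. The dyadic summation follows the construction of rough solutions in \cite{IT}. Differentiating the Newtonian kernel in both variables at once is taken from \cite{GL}. Recovering normal derivatives of the force from its divergence and curl, and fixing the weight by a choice of $\eta_0$, are taken from Had\v zi\'c and Jang \cite{HJ}. Symmetrizing a system by adding a multiple of a constraint is a classical device going back to Godunov.

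We mention the other results closest to ours. In \cite{HJ}, global expanding solutions are constructed without symmetry, together with the local theory they require, for $\gamma=1+1/n$ with $n\ge2$ an integer and for $\gamma<14/13$. Luo, Xin and Zeng \cite{LXZ} proved uniqueness of classical solutions for $1<\gamma\le2$, and existence in spherical symmetry. Other radial results are in \cite{J,M,CL}. We know of no earlier existence theorem without symmetry for $\gamma\ge3$. The theory of \cite{IT} needs more than $\alpha+5$ normal derivatives in three dimensions, which exceeds $3\alpha+4$ exactly when $\gamma\ge3$.

Sections \ref{s2}--\ref{s5} contain the formulation and the tools. Section \ref{s6} estimates the force. Sections \ref{s7} and \ref{s8} construct and estimate the approximate solutions. Theorem \ref{t2} is proved in Section \ref{s9}, and Theorems \ref{t3} and \ref{t1} in Section \ref{s10}.

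\section{Lagrangian formulation}\label{s2}
\subsection{The system on a fixed domain}
Fix a bounded open set $\Omega$ with smooth boundary and a function $w\in C^\infty(\bar\Omega)$, with $w>0$ in $\Omega$ and $w=0$, $\nabla w\neq0$ on $\partial\Omega$. Let $\eta(t):\Omega\to\Omega(t)$ be the flow map, and put $v=\eta_t$, $F=D\eta$, $J=\det F$. We do not require $\eta_0=\eta(0)$ to be the identity. Instead we require $\rho\circ\eta=w^\alpha/J$. Define
\[
\Pi=J^{-1/\alpha}\mathsf p(wJ^{-1/\alpha}),\qquad \Sigma(F)=-\Pi F^{-T},\qquad \D_a\Theta=w^{-a}\Div(w^{a+1}\Theta),
\]
with the divergence taken row by row, and write $\D=\D_\alpha$. The dependence of $\Sigma$ on $x$ is smooth and is suppressed. Then \eqref{ep} becomes
\begin{equation}\label{lag}
\eta_t=v,\qquad v_t=\D\Sigma(F)+G[\eta],
\end{equation}
where the force $G[\eta]=(\nabla\phi)\circ\eta$ is
\begin{equation}\label{force}
G[\eta](x)=\int_\Omega K(\eta(x)-\eta(z))\,w^\alpha(z)\,dz,\qquad K(a)=-a/|a|^3 .
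\end{equation}

\subsection{The Cauchy invariant}
A \emph{Lipschitz solution} is a distributional solution of \eqref{lag} such that $v\in W^{1,\infty}((0,T)\times\Omega)$, the maps $\eta(t)$ are uniformly bi-Lipschitz, and $J>0$.

For such a solution, a change of variables gives $\nabla P(\rho)=\rho\,(G-v_t)\circ\eta^{-1}$ for almost every $t$. So $\rho$ is locally Lipschitz in $\Omega(t)$, and
\begin{equation}\label{grad}
F^T\big(\D\Sigma(F)+G\big)=\nabla\big((\phi-h(\rho))\circ\eta\big),\qquad h'=P'/\rho .
\end{equation}
Write $\Curl\theta=D\theta-(D\theta)^T$. Since $(F^Tv)_t=F^Tv_t+\frac12\nabla|v|^2$, the matrix
\begin{equation}\label{cauchy}
\Curl(F^Tv)=F^TDv-(Dv)^TF
\end{equation}
does not depend on time. In the theorems, $\omega_0$ is always its initial value.

\section{Notation}\label{s3}
\subsection{Derivatives}
Let $\mathcal Z$ consist of the vector fields $w_{,k}\partial_l-w_{,l}\partial_k$ and $w\partial_l$. They satisfy $Zw\in wC^\infty(\bar\Omega)$, and they span at least a plane at each point of $\bar\Omega$. Any product of $k$ of them is denoted by $Z^k$.

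A \emph{word} $X$ is a product of $|X|\ge0$ letters from $\mathcal Z\cup\{\partial_1,\partial_2,\partial_3\}$. The number of letters $\partial_l$ in it is $j(X)$. Each $[Z,\partial_l]$ is a smooth combination of the $\partial_k$. Put
\[
|f|_{(n)}=\sum_{|X|\le n}w^{j(X)/2}|Xf|,\qquad
\langle f,g\rangle_{n,a}=\sum_{|X|\le n}\int_\Omega w^{a+j(X)}Xf\cdot Xg\,dx .
\]
The flow of $\nabla w/|\nabla w|^2$ gives collar coordinates $(x',y)\in\partial\Omega\times[0,y_0]$, in which $y=w$ and $\partial_y$ is orthogonal to the level sets. With $\bar\partial$ denoting derivatives in $x'$, we have there
\begin{equation}\label{collar}
|f|_{(n)}\simeq\sum_{k+j\le n}y^{j/2}|\bar\partial^k\partial_y^jf|,\qquad
\sum_{k\le n}|Z^kf|\simeq\sum_{k+j\le n}y^{j}|\bar\partial^k\partial_y^jf| .
\end{equation}

\subsection{Function spaces}
Let $L^p_a=L^p(\Omega,w^adx)$. Let $H^n_a$ and $V^n$ be the completions of $C^\infty(\bar\Omega)$ in the norms
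\[
\|f\|_{n,a}=\langle f,f\rangle_{n,a}^{1/2},\qquad \|f\|_{V^n}=\|f\|_{n,\alpha}+\|Df\|_{n,\alpha+1}.
\]
For $U=(\eta,v)$ and $\U=(\eta,v,\omega)$ put
\[
\|\U\|_n=\|\eta\|_{V^n}+\|v\|_{n,\alpha}+\|\omega\|_{n,\alpha+1}.
\]
Given $\sigma$, fix an integer $N>\max(\sigma,3\alpha+8)$; the theorems hold for every such choice. For $\lambda=1,2,4,\dots$ define
\[
c_\lambda(\U)=\inf_{\mathbf V\in C^\infty(\bar\Omega)}\lambda^\sigma\big(\|\U-\mathbf V\|_0+\lambda^{-N}\|\mathbf V\|_N\big),\qquad
\|\U\|_{\B^\sigma_q}=\|c_\lambda(\U)\|_{\ell^q}.
\]
So $\B^\sigma_q$ is the real interpolation space with parameters $(\sigma/N,q)$ between orders $0$ and $N$. Note that $c_{2\lambda}\le2^\sigma c_\lambda$ and $c_\lambda(\U)\le\lambda^\sigma\|\U\|_0$.

The control quantity is $m(U)=|U|_*+\beta(\eta)$, where
\[
|U|_*=\|\eta\|_{L^\infty}+\|v\|_{W^{1,\infty}}+\big\||F|_{(1)}\big\|_{L^\infty},\qquad
\beta(\eta)=\sup_{x\ne z}\frac{|x-z|}{|\eta(x)-\eta(z)|}.
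\]
On each set $\{m\le M\}$, the function $m$ is uniformly continuous for $|\cdot|_*$. Small perturbations in $|\cdot|_*$ preserve $J>0$, which we always assume.

Implicit constants may depend on $\Omega,w,P,\sigma,q,N$, and on the bounds $M,T$ where these appear. They never depend on $\lambda$ or on the parameter $\kappa$ below. Inequalities are proved for smooth functions and extend by density.

\section{Preliminaries}\label{s4}
\subsection{Hardy and Gagliardo--Nirenberg inequalities}
We use Hardy's inequality (see \cite{K}): for $b>-1$ and $1\le p<\infty$,
\begin{equation}\label{hardy}
\int_\Omega w^b|f|^p\lesssim\int_\Omega w^{b+p}(|f|^p+|Df|^p).
\end{equation}
Together with the definitions, it gives, for $a>0$,
\begin{equation}\label{shift}
\|Df\|_{n-1,a+1}\lesssim\|f\|_{n,a},\qquad \|f\|_{n-1,a}+\|wDf\|_{n-1,a}\lesssim\|f\|_{n,a+1}.
\end{equation}
In particular $\|\D\Theta\|_{n-1,\alpha}\lesssim\|\Theta\|_{n,\alpha+1}$.

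\begin{lemma}\label{gn}
Let $a>0$, $l\in\{0,1\}$, $l\le k\le n$, $l<n$, and $\theta=(k-l)/(n-l)$. Then
\[
\big\||f|_{(k)}\big\|_{L^{2/\theta}_a}\lesssim\big\||f|_{(l)}\big\|_{L^\infty}^{1-\theta}\|f\|_{n,a}^\theta,\qquad
\|f\|_{k,a}\lesssim\|f\|_{0,a}^{1-k/n}\|f\|_{n,a}^{k/n}.
\]
\end{lemma}
\begin{proof}
Both bounds follow by log-convexity in $k$ from
\begin{equation}\label{three}
\big\||f|_{(k)}\big\|_{L^p_a}^2\lesssim\big\||f|_{(k-1)}\big\|_{L^s_a}\big\||f|_{(k+1)}\big\|_{L^r_a},
\end{equation}
where $2/p=1/s+1/r$ and $2\le p,r<\infty$. Words shorter than $k$ satisfy this by H\"older's inequality.

Let $X=YX'$ have length $k$, with $Y$ a letter. Put $g=X'f$, $j=j(X)$ and $b=a+jp/2$. Integration by parts gives
\[
\int w^b|Yg|^p\lesssim\int w^b|g||Yg|^{p-2}\Big(|Y^2g|+|Yg|+\frac{|Yw|}{w}|Yg|\Big).
\]
If $Y\in\mathcal Z$, then $|Yw|\lesssim w$, and H\"older's inequality gives \eqref{three}. If $Y=\partial_l$, attach the weight $w^{(j-1)/2}$ to $g$ and $w^{(j+1)/2}$ to the bracket. The only new factor is $w^{(j-1)/2}Yg$. By \eqref{hardy}, its $L^r_a$ norm is bounded by that of $|f|_{(k+1)}$.
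\end{proof}

The Leibniz rule, H\"older's inequality and Lemma \ref{gn} with $l=0$ give the usual Moser estimates. If $|f|,|f_i|\le M$, $\sum|X_i|\le n$, and $\Psi$ is smooth near the range of $(x,f)$, then
\begin{equation}\label{moser}
\Big\|\prod_iw^{j(X_i)/2}X_if_i\Big\|_{L^2_a}\lesssim1+\sum_i\|f_i\|_{n,a},\qquad
\|\Psi(x,f)\|_{n,a}\lesssim1+\|f\|_{n,a}.
\end{equation}
Using $l=1$ for $f$, and $l=0$ with $n-1$ for $g$, we also get
\begin{equation}\label{kp}
\|X(fg)-fXg\|_{L^2_{a+j(X)}}\lesssim1+\|f\|_{n,a}+\|g\|_{n-1,a}
\end{equation}
whenever $|X|\le n$ and $|f|_{(1)}+|g|\le M$.

\subsection{Embedding inequalities}
\begin{lemma}\label{emb}
For real $\lambda\ge1$, let $A=\|\U\|_0+\lambda^{-N}\|\U\|_N$. Then $\|\U\|_n\lesssim\lambda^nA$ for $n\le N$, and $|U|_*+\|\omega\|_{L^\infty}\lesssim\lambda^{\alpha+4}A$.
\end{lemma}
\begin{proof}
The first bound is Lemma \ref{gn}. For the second we may take $\lambda$ large. We claim that
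\begin{equation}\label{pt}
|f(x)|\lesssim\lambda^{3/2}(w(x)+\lambda^{-2})^{-\frac a2-\frac14}\sum_{n\le\lceil a\rceil+4}\lambda^{-n}\|f\|_{n,a}.
\end{equation}
Outside the collar, apply $H^2\subset L^\infty$ on a cube of side $\lambda^{-1}$. If $y\ge4\lambda^{-2}$, apply it on a box with sides $\lambda^{-1},\lambda^{-1},\lambda^{-1}\sqrt y$, and use \eqref{collar}.

If $y<4\lambda^{-2}$, rescale the box with sides $\lambda^{-1},\lambda^{-1},5\lambda^{-2}$ resting on $y=0$ to unit size. On the unit box, $\lceil a\rceil+2$ applications of Hardy's inequality in $y$ bound the $H^2$ norm by the weighted norm of order $\lceil a\rceil+4$. Scaling back gives \eqref{pt}.

Now use \eqref{pt} with $a=\alpha$ for $\eta,v$, with $a=\alpha+1$ for $F,\omega,ZF,Dv$, and with $a=\alpha+2$ for $DF$. By \eqref{shift}, each of $ZF$, $Dv$ and $w^{1/2}DF$ is $O(\lambda^{\alpha+4}A)$, and the others are smaller.
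\end{proof}

Given $\U\in\B^\sigma_\infty$ with $\sigma>\alpha+4$, choose smooth $\U_\lambda$ with
\begin{equation}\label{near}
\lambda^\sigma\big(\|\U-\U_\lambda\|_0+\lambda^{-N}\|\U_\lambda\|_N\big)\le c_\lambda(\U)+\lambda^{\sigma-N}.
\end{equation}
Put $\bar c_\lambda=\sup_{\mu\ge\lambda}c_\mu(\U)+\lambda^{\sigma-N}$. Applying Lemma \ref{emb} to $\U_{2\mu}-\U_\mu$ and summing, we obtain
\begin{equation}\label{tele}
\|\U-\U_\lambda\|_1\lesssim\lambda^{1-\sigma}\bar c_\lambda,\qquad
|U-U_\lambda|_*+\|\omega-\omega_\lambda\|_{L^\infty}\lesssim\lambda^{\alpha+4-\sigma}\bar c_\lambda .
\end{equation}

\subsection{An inequality for difference quotients}
\begin{lemma}\label{dq}
Let $d\mu=|x-z|^{-2}w^\alpha(x)w^\alpha(z)\,dx\,dz$, a finite measure on $\Omega\times\Omega$. For $2\le p<\infty$ and Lipschitz $f$,
\[
\iint\frac{|f(x)-f(z)|^p}{|x-z|^p}\,d\mu\lesssim\int_\Omega w^{\alpha+1}(|f|^p+|Df|^p).
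\]
\end{lemma}
\begin{proof}
Pairs at distance bounded below are handled by \eqref{hardy}. The remaining pairs lie in one of finitely many interior balls or collar cubes.

In a collar cube, bound the quotient by the mean of $|Df|^p$ over the segment from $x$ to $z$. Write $x=\xi-se$ and $z=\xi+s'e$, with $\xi$ on the segment and $|e|=1$. The integral is then at most $C\int|Df(\xi)|^pW(\xi)\,d\xi$. By the symmetry in $x$ and $z$, we may take
\[
W=\int_0^1\!\int_0^C\!\!\int_0^C\frac{(y-s\tau)_+^\alpha\,(y+s'\tau)^\alpha}{s+s'}\,ds\,ds'\,d\tau ,
\]
where $y$ and $\tau$ are the normal components of $\xi$ and $e$.

The first factor is at most $y^\alpha$ and vanishes for $s>y/\tau$. The second is $\lesssim y^\alpha+(s'\tau)^\alpha$. With $\delta=\min(\alpha,\frac12)$ we have $(s+s')^{-1}\le s^{-\delta}s'^{\,\delta-1}$. Hence
\[
W\lesssim y^\alpha\int_0^1\Big(y^\alpha(y/\tau)^{1-\delta}+\tau^\alpha\,y/\tau\Big)d\tau\lesssim y^{\alpha+1}.
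\]
In an interior ball the same computation gives $W\lesssim1$.
\end{proof}

\section{Some structural identities}\label{s5}
\subsection{Integration by parts at order $N$}
Split $\langle g,\varphi\rangle_{N,\alpha}=\langle g,\varphi\rangle'+\langle g,\varphi\rangle''$, where the first part collects the words with $j(X)=0$. Let $\mathcal Y$ be the completion of $C^\infty(\bar\Omega)$ in the norm
\[
\|g\|_{\mathcal Y}=\|g\|_{N-1,\alpha}+\sum_{k\le N}\|Z^kg\|_{0,\alpha}.
\]

\begin{lemma}\label{ibp}
We have $\langle\D\Theta,\varphi\rangle_{N,\alpha}=-\langle\Theta,D\varphi\rangle_{N,\alpha+1}+\mathcal R(\Theta,\varphi)$, and
\begin{gather*}
|\mathcal R(\Theta,\varphi)|\lesssim\|\Theta\|_{N,\alpha+1}\|\varphi\|_{N,\alpha},\\
|\langle g,\varphi\rangle'|\lesssim\|g\|_{\mathcal Y}\|\varphi\|_{N,\alpha},\qquad
|\langle g,\varphi\rangle''|\lesssim\|g\|_{N-1,\alpha}\|\varphi\|_{V^N}.
\end{gather*}
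\end{lemma}
\begin{proof}
Let $\Theta^k$ be the columns of $\Theta$. From $\D_a\Theta=w\,\partial_k\Theta^k+(a+1)w_{,k}\Theta^k$ we find
\begin{align*}
\partial_l\D_a\Theta-\D_{a+1}\partial_l\Theta&=(w_{,l}\partial_k-w_{,k}\partial_l)\Theta^k+(a+1)w_{,kl}\Theta^k,\\
Z\D_a\Theta-\D_aZ\Theta&=(Zw)\partial_k\Theta^k+w[Z,\partial_k]\Theta^k+(a+1)(Zw_{,k})\Theta^k .
\end{align*}
Let $|X|\le N$ and $j=j(X)$. Then $X\D\Theta-\D_{\alpha+j}X\Theta$ is a smooth combination of three kinds of terms:
\begin{itemize}
\item $X'\Theta$ with $|X'|\le N$ and $j(X')\le j-1$;
\item $X'\Theta$ with $|X'|\le N-1$ and $j(X')\le j$;
\item $wX'\Theta$ with $|X'|\le N$ and $j(X')\le j+1$.
\end{itemize}
Each is bounded in $L^2_{\alpha+j}$ by $\|\Theta\|_{N,\alpha+1}$, the second kind by \eqref{shift}. Next,
\[
\int w^{\alpha+j}\D_{\alpha+j}X\Theta\cdot X\varphi=-\int w^{\alpha+j+1}X\Theta:DX\varphi .
\]
The commutator $[D,X]$ is a smooth combination of words with $|X'|\le N$ and $j(X')\le j+1$. This proves the bound on $\mathcal R$.

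The bound on $\langle\cdot,\cdot\rangle'$ is immediate. If $j\ge1$, write $X$ as a smooth combination of words $\partial_lX'$ with $|X'|\le N-1$ and $j(X')\le j-1$, and integrate by parts once. The result is at most
\[
C\|X'g\|_{L^2_{\alpha+j-1}}\big(\|DX\varphi\|_{L^2_{\alpha+j+1}}+\|X\varphi\|_{L^2_{\alpha+j-1}}\big),
\]
and \eqref{hardy} finishes the proof.
\end{proof}

\subsection{A coercive extension of the system}
Let $\Pi^*=-J\partial_J\Pi$, which is nonnegative by \eqref{eos}. For matrices $H$ and $C$ put
\[
\bA(F)H=\big(\Pi^*\tr(HF^{-1})I+\Pi HF^{-1}\big)F^{-T},\qquad \bB(F)C=\Pi F^{-T}CF^{-1}F^{-T}.
\]
Then
\[
\bA H:\tilde H=\Pi^*\tr(HF^{-1})\tr(\tilde HF^{-1})+\Pi\,HF^{-1}:\tilde HF^{-1},
\]
so $\bA$ is symmetric and positive definite. Differentiating $\Sigma$ gives
\begin{equation}\label{dsig}
\Sigma'(F)H=\bA(F)H-\bB(F)(F^TH-H^TF).
\end{equation}
By \eqref{cauchy}, every Lipschitz solution, with $\Theta=\Sigma(F)$ and $\omega=\omega_0$, satisfies
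\begin{equation}\label{ext}
\eta_t=v,\qquad v_t=\D\Theta+G[\eta],\qquad\Theta_t=\bA(F)Dv-\bB(F)\omega .
\end{equation}
We regard the time-independent matrix $\omega$ as a free parameter in \eqref{ext}. The converse is the next lemma.

\begin{lemma}\label{con}
Let $(\eta,v,\Theta)$ solve \eqref{ext} on $[0,T]$, with $m(U)$, $\|\U\|_4$ and $\|\Theta\|_{4,\alpha+1}$ bounded. If $\Theta=\Sigma(F)$ and $\omega=\Curl(F^Tv)$ at $t=0$, then $\Theta=\Sigma(F)$ for all $t$.
\end{lemma}
\begin{proof}
Put $\Xi=\Theta-\Sigma(F)$, $f=\D\Xi$ and $C=\Curl(F^Tv)-\omega$. By \eqref{dsig} and \eqref{grad},
\[
\Xi_t=\bB(F)C,\qquad C_t=F^TDf-(Df)^TF .
\]
By \eqref{moser}, $\Xi_t$ is bounded in $H^3_{\alpha+1}$, so $f$ and $f_t$ are bounded in $H^2_\alpha$. This justifies the following computation. Let $I=\int w^{\alpha+1}\Pi\,|F^{-T}CF^{-1}|^2$. Since $C$ is antisymmetric and $F_t$ is bounded,
\[
I'=4\int w^{\alpha+1}\bB(F)C:Df+O(I)=-4\int w^\alpha f_t\cdot f+O(I).
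\]
So $I+2\|f\|_{0,\alpha}^2$ vanishes by Gronwall's inequality. Hence $C=0$ and $\Xi=0$.
\end{proof}

\section{The estimates for the potential force}\label{s6}
Let $\|\cdot\|^{(\lambda)}_{n,a}$ be the norm $\|\cdot\|_{n,a}$ with the integrals restricted to $\{w>\lambda^{-2}\}$. Put
\[
\Lambda=\Lambda_\lambda=\lambda^{N-3\alpha-4}\ \text{ if }\alpha\notin\mathbb N,\qquad \Lambda=1\ \text{ if }\alpha\in\mathbb N .
\]
We estimate the force together with its derivative in the direction $v$. Write $\G=(G[\eta],G'[\eta]v)$.

\begin{proposition}\label{grav}
Let $U=(\eta,v)$ be smooth, with $\|U\|_{W^{1,\infty}}+\beta(\eta)\le M$. Then
\begin{align}
\|Z^k\G\|_{L^{2n/k}_\alpha}&\lesssim(1+\|U\|_{V^n})^{k/n}\qquad(0\le k\le n,\ 1\le n\le N),\label{g1}\\
\|\G\|^{(\lambda)}_{N-1,\alpha}&\lesssim\Lambda+\|U\|_{N,\alpha}.\label{g2}
\end{align}
For any Lipschitz maps $\eta,\tilde\eta$ with $\beta(\eta),\beta(\tilde\eta)\le M$,
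\begin{equation}\label{g3}
\|G[\eta]-G[\tilde\eta]\|_{0,\alpha}\lesssim\|\eta-\tilde\eta\|_{V^0}.
\end{equation}
\end{proposition}
\begin{proof}
\textbf{Step 1. Tangential derivatives.} We have
\[
\G(x)=\int\mathcal K(U(x)-U(z))w^\alpha(z)\,dz,\qquad\mathcal K(a,b)=(K(a),K'(a)b).
\]
The $r$-th derivatives of $\mathcal K$ at $U(x)-U(z)$ are $O(|x-z|^{-2-r})$.

The flow of a field in $\mathcal Z$ preserves $\bar\Omega$ and multiplies $w^\alpha dz$ by a smooth factor. Move both $x$ and $z$ along a composition of $k$ such flows, and differentiate in the flow parameters. This bounds $|Z^k\G(x)|$ by a sum of terms
\[
\int\frac{w^\alpha(z)}{|x-z|^2}\prod_{i=1}^r\frac{|Z^{k_i}U(x)-Z^{k_i}U(z)|}{|x-z|}\,dz,\qquad k_i\ge1,\quad\sum k_i\le k,
\]
where $r=0$ is allowed.

By Jensen's and H\"older's inequalities, the $L^{2n/k}_\alpha$ norm of such a term is bounded by the product of the $L^{2n/k_i}(\mu)$ norms of the quotients. Now $|Z^{k_i}U|+|DZ^{k_i}U|\lesssim|DU|_{(k_i)}$. So Lemmas \ref{dq} and \ref{gn} bound the $i$-th norm by $C\|DU\|_{n,\alpha+1}^{k_i/n}$. This proves \eqref{g1}.

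For \eqref{g3}, use $|K(a)-K(\tilde a)|\lesssim|a-\tilde a|\min(|a|,|\tilde a|)^{-3}$, Jensen's inequality, and Lemma \ref{dq} with $p=2$.

\textbf{Step 2. Normal derivatives.} The matrix $DG\,F^{-1}=(\nabla^2\phi)\circ\eta$ is symmetric, with trace $-4\pi w^\alpha/J$. A symmetric trace-free matrix that vanishes on a plane is zero. Hence the linear map
\[
H\longmapsto\Big((HZ(x))_{Z\in\mathcal Z},\ \tr(HF^{-1}),\ HF^{-1}-(HF^{-1})^T\Big)
\]
is injective for each $x\in\bar\Omega$, and it has a left inverse that is smooth in $(x,F)$. Apply this inverse with $H=DG$, and differentiate in the direction $v$. We get
\begin{equation}\label{dc}
D\G=\sum_{Z\in\mathcal Z}\Psi_Z(x,DU)Z\G+\Psi_0(x,DU)w^\alpha
\end{equation}
with smooth coefficients.

Let $n=N-1$, $|X|\le n$ and $j=j(X)\ge1$. Apply the letters of $X$ one at a time. Whenever $\partial_l$ falls on $Z^k\G$, commute it to the right and use \eqref{dc}. By induction, $X\G$ is a sum of terms of the two forms
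\begin{align*}
&\Psi(x,DU)\,X_1DU\cdots X_rDU\;Z^k\G,&&k+\textstyle\sum_{i\ge1}|X_i|\le n,\\
&\Psi(x,DU)\,X_1DU\cdots X_rDU\;X_0(w^\alpha),&&\textstyle\sum_{i\ge0}|X_i|\le n-1 .
\end{align*}
In both forms $\sum j(X_i)\le j-1$, because the first letter $\partial_l$ is used up by \eqref{dc}. Thus $w^{\alpha+j}\lesssim w^{\alpha+1}\prod w^{j(X_i)}$.

By H\"older's inequality, Lemma \ref{gn} and \eqref{g1}, the first form is bounded in $L^2_{\alpha+j}$ by $C(1+\|U\|_{V^{N-1}})$.

For the second form, fix a smooth $\chi$ with $\chi=0$ on $[0,\frac12]$ and $\chi=1$ on $[1,\infty)$. On $\{w>\lambda^{-2}\}$ we may replace $w^\alpha$ by $r_\lambda=\chi(\lambda^2w)w^\alpha$. If $\alpha\in\mathbb N$, take $r_\lambda=w^\alpha$ instead. Then \eqref{moser} gives the bound $C(1+\|U\|_{V^{N-1}}+\|r_\lambda\|_{N-2,\alpha+1})$. Since $|X_0r_\lambda|\lesssim w^{\alpha-j(X_0)}$, for $\alpha\notin\mathbb N$ we have
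\[
\|r_\lambda\|_{N-2,\alpha+1}^2\lesssim1+\int_{\lambda^{-2}/2}^{1}y^{3\alpha+1-(N-2)}\,dy\lesssim\Lambda^2 .
\]
Words with $j=0$ are covered by \eqref{g1}. Finally $\|U\|_{V^{N-1}}\lesssim\|U\|_{N,\alpha}$, so \eqref{g2} follows.
\end{proof}

\section{The approximate problem}\label{s7}
\subsection{Regularizing the force}
Let $\lambda$ be large and $\epsilon=\lambda^{-2}$. Choose numbers $a_i$ with $\sum_{i=1}^{N+1}a_i(-i)^l=1$ for $0\le l\le N$. Put $S_\lambda f=f$ on $\{w\ge\epsilon\}$, and use Hestenes' reflection in the remaining layer:
\[
S_\lambda f(x',y)=\sum_{i=1}^{N+1}a_if(x',\epsilon+i(\epsilon-y)),\qquad y<\epsilon .
\]
If $f$ is smooth in $\Omega$, then $S_\lambda f\in C^N(\bar\Omega)$. The reflected points lie further from the boundary than $(x',y)$. So \eqref{collar} gives
\begin{equation}\label{S1}
\begin{gathered}
\|S_\lambda f\|_{n,\alpha}\lesssim\|f\|^{(\lambda)}_{n,\alpha}\quad(n\le N),\\
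\sum_{k\le N}\|Z^kS_\lambda f\|_{0,\alpha}\lesssim\sum_{k\le N}\|Z^kf\|_{0,\alpha}.
\end{gathered}
\end{equation}

The function $(S_\lambda-S_{2\lambda})f$ is supported in $\{y\le\epsilon\}$ and depends only on the values of $f$ for $\epsilon/4\le y\le(N+2)\epsilon$. It vanishes if $f$ is a polynomial in $y$ of degree at most $N$. By Taylor's formula, its $L^2_\alpha$ norm is $\lesssim\lambda^{1-N}\|f\|^{(2\lambda)}_{N-1,\alpha}$. Since $\alpha>0$, \eqref{hardy} gives
\[
\|\varphi1_{\{w\le\epsilon\}}\|_{L^2_\alpha}\le\lambda^{-1}\|\varphi\|_{L^2_{\alpha-1}}\lesssim\lambda^{-1}\|\varphi\|_{V^0}.
\]
Therefore
\begin{equation}\label{S2}
|\langle(S_\lambda-S_{2\lambda})f,\varphi\rangle_{0,\alpha}|\lesssim\lambda^{-N}\|f\|^{(2\lambda)}_{N-1,\alpha}\|\varphi\|_{V^0}.
\end{equation}

\subsection{A degenerate elliptic equation}
Let $Lu=\D Du$. The following regularity statement is of a classical type. We include a proof.

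\begin{lemma}\label{res}
For $\kappa>0$ and $f\in C^\infty(\bar\Omega)$, the equation $u-\kappa Lu=f$ has a unique solution $u\in C^\infty(\bar\Omega)$.
\end{lemma}
\begin{proof}
The Lax--Milgram theorem gives a unique weak solution $u\in V^0$, which is smooth in $\Omega$. Pull the variational problem back by a composition of flows of fields in $\mathcal Z$. The resulting coercive problem on $V^0$ depends smoothly on the flow parameters, and so does its solution. Hence $Z^ku\in V^0$ for all $k$.

Sobolev's inequality on unit boxes in $(x',\log y)$ now gives $\bar\partial^ku=O(y^{-(\alpha+1)/2})$ and $\partial_yu=O(y^{-(\alpha+2)/2})$.

In the collar, the equation reads $\partial_y(y^{\alpha+1}k_1\partial_yu)=y^\alpha R$. Here $k_1>0$ is smooth, and $R$ is a smooth function plus a smooth combination of $u,\bar\partial u,\bar\partial^2u$. Since $y^{\alpha+1}\partial_yu\to0$ at the boundary,
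\[
\partial_yu=k_1^{-1}\int_0^1\tau^\alpha R(x',\tau y)\,d\tau .
\]
If all $\bar\partial^ku$ are $O(y^{-b})$ with $0\le b<\alpha+1$, then so are all $\bar\partial^k\partial_yu$. Integrating in $y$ improves $b$ to $(b-\frac12)_+$. Thus all $\bar\partial^ku$ are bounded. The same formula then bounds $\bar\partial^k\partial_y^ju$, by induction on $j$.
\end{proof}

Let $u-\kappa Lu=\D\Theta+g$, with $\Theta$ and $g$ smooth. Lemma \ref{ibp} gives, for $\varphi\in V^N$,
\begin{equation}\label{weak}
\langle u,\varphi\rangle_{N,\alpha}+\langle\Theta+\kappa Du,D\varphi\rangle_{N,\alpha+1}
=\mathcal R(\Theta+\kappa Du,\varphi)+\langle g,\varphi\rangle_{N,\alpha}.
\end{equation}
Take $\varphi=u$. For $\kappa$ below a fixed constant, Young's inequality yields
\begin{equation}\label{ell}
\sqrt\kappa\,\|u\|_{N,\alpha}+\kappa\|Du\|_{N,\alpha+1}\lesssim\|\Theta\|_{N,\alpha+1}+\|g\|_{\mathcal Y}.
\end{equation}
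So $(\Theta,g)\mapsto u$ extends to a bounded map $H^N_{\alpha+1}\times\mathcal Y\to V^N$, and \eqref{weak} and \eqref{ell} persist.

\subsection{Solving the $\kappa$-problem}
Given a smooth $\omega$, consider
\begin{equation}\label{kap}
\eta_t=v,\qquad v_t-\kappa Lv_t=\D\Theta+S_\lambda G[\eta],\qquad\Theta_t=\bA(F)Dv-\bB(F)\omega .
\end{equation}
We solve the second equation for $v_t$ as above. Then \eqref{kap} is an ordinary differential equation for $(\eta,v,\Theta)$ in the open subset of $V^N\times V^N\times H^N_{\alpha+1}$ where $\beta(\eta)<\infty$ and $J>0$.

By Lemmas \ref{gn} and \ref{emb}, $H^N_{\alpha+1}$ is an algebra on which smooth functions act in a locally Lipschitz way. By Proposition \ref{grav} and \eqref{S1}, $v\mapsto S_\lambda G'[\eta]v$ is bounded from $V^N$ to $\mathcal Y$, locally uniformly in $\eta$. So $\eta\mapsto S_\lambda G[\eta]$ is locally Lipschitz from $V^N$ to $\mathcal Y$.

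Picard's theorem gives a unique local solution. It continues as long as its norm and $m(U)$ remain bounded.

\section{$\kappa$-independent estimates}\label{s8}
\subsection{The higher-order energy estimate}
Put
\[
E=\|\U\|_N+\|\Theta\|_{N,\alpha+1}+\sqrt\kappa\,\|Dv\|_{N,\alpha+1}.
\]

\begin{proposition}\label{high}
If a solution of \eqref{kap} satisfies $m(U)\le M$ and $|\omega|\le M$ on $[0,T]$, then
\[
E(t)+\sqrt\kappa\,\|v_t(t)\|_{N,\alpha}\lesssim E(0)+\Lambda\qquad\text{on }[0,T].
\]
\end{proposition}
\begin{proof}
Let $g=S_\lambda G[\eta]$. Use Proposition \ref{grav} for $(\eta,0)$ and for $(\eta,v)$, together with \eqref{S1} and \eqref{ell}. This gives
\begin{equation}\label{aux}
\|g\|_{\mathcal Y}+\|g_t\|_{N-1,\alpha}+\sqrt\kappa\,\|v_t\|_{N,\alpha}+\kappa\|Dv_t\|_{N,\alpha+1}\lesssim E+\Lambda .
\end{equation}
For $|X|\le N$ put $Q_X=X\Theta-\bA XF$. Since $F_t=Dv$,
\[
\partial_tQ_X=X(\bA Dv)-\bA XDv-\bA_tXF-X(\bB\omega).
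\]
By \eqref{kp}, \eqref{moser} and \eqref{shift}, this is $O(1+E)$ in $L^2_{\alpha+1+j(X)}$. Therefore
\begin{equation}\label{slow}
\|\eta\|_{N,\alpha}+\|g\|_{N-1,\alpha}+\sum_X\|Q_X\|_{L^2_{\alpha+1+j(X)}}\lesssim I(t),
\end{equation}
where $I(t)=E(0)+\Lambda+\int_0^t(E+\Lambda)$.

Now take $u=v_t$ and $\varphi=v$ in \eqref{weak}, and integrate in time. By the symmetry of $\bA$,
\[
X\Theta:XF_t=\partial_t\big(\tfrac12\bA XF:XF+Q_X:XF\big)-\tfrac12\bA_tXF:XF-\partial_tQ_X:XF .
\]
The terms $\mathcal R(\Theta+\kappa Dv_t,v)$ and $\langle g,v\rangle'$ are $O((E+\Lambda)^2)$, by Lemma \ref{ibp} and \eqref{aux}. In the remaining force term we integrate by parts in time:
\[
\int_0^t\langle g,v\rangle''=\langle g,\eta\rangle''\Big|_0^t-\int_0^t\langle g_t,\eta\rangle'' .
\]
By Lemma \ref{ibp}, this involves only the $H^{N-1}_\alpha$ norms of $g$ and $g_t$. Using the positivity of $\bA$ and \eqref{slow}, we arrive at
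\[
\|v\|_{N,\alpha}^2+\kappa\|Dv\|_{N,\alpha+1}^2+\|F\|_{N,\alpha+1}^2\lesssim I^2+I\,\|F\|_{N,\alpha+1}+\int_0^t(E+\Lambda)^2 .
\]
Absorb $\|F\|_{N,\alpha+1}$ on the left, and recover $\Theta$ from $X\Theta=Q_X+\bA XF$. Then $E^2\lesssim(E(0)+\Lambda)^2+\int_0^tE^2$. Gronwall's inequality and \eqref{aux} finish the proof.
\end{proof}

\subsection{The estimate for differences}
Consider two triples $(\eta,v,\Theta)$ and $(\tilde\eta,\tilde v,\tilde\Theta)$ that satisfy the first and third equations of \eqref{ext}, with parameters $\omega$ and $\tilde\omega$. Assume that the velocities are Lipschitz in $(t,x)$ and the stresses are bounded. Assume also that $|F|,|F^{-1}|,|Dv|,|\omega|\le M$, and likewise for the second triple. We denote differences by $\delta$.

\begin{proposition}\label{low}
Suppose that $\delta v_t=\D\delta\Theta+f+e$ on $[0,T]$, where
\[
\|f\|_{0,\alpha}\lesssim\|\delta\eta\|_{V^0}+\varepsilon,\qquad
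|\langle e,\varphi\rangle_{0,\alpha}|+|\langle e_t,\varphi\rangle_{0,\alpha}|\le\varepsilon\|\varphi\|_{V^0}\quad\text{for all }\varphi .
\]
Then $E_0=\|\delta\U\|_0+\|\delta\Theta\|_{0,\alpha+1}$ satisfies $E_0(t)\lesssim E_0(0)+\varepsilon$.
\end{proposition}
\begin{proof}
Test the equation with $\delta v$. A cutoff at $w\sim s$ produces an error $O(s^{\alpha+1})$, so there is no boundary term:
\[
\tfrac12\tfrac{d}{dt}\|\delta v\|_{0,\alpha}^2+\langle\delta\Theta,\delta F_t\rangle_{0,\alpha+1}=\langle f+e,\delta v\rangle_{0,\alpha}.
\]
The quantity $Q=\delta\Theta-\bA(F)\delta F$ satisfies
\[
Q_t=(\bA(F)-\bA(\tilde F))D\tilde v-\bA(F)_t\,\delta F-\bB(F)\omega+\bB(\tilde F)\tilde\omega ,
\]
so $|Q_t|\lesssim|\delta F|+|\delta\omega|$. Write
\[
\delta\Theta:\delta F_t=\partial_t\big(\tfrac12\bA\,\delta F:\delta F+Q:\delta F\big)-\tfrac12\bA_t\delta F:\delta F-Q_t:\delta F ,
\]
and $\langle e,\delta v\rangle=\frac d{dt}\langle e,\delta\eta\rangle-\langle e_t,\delta\eta\rangle$. As in Proposition \ref{high}, we obtain $E_0^2\lesssim(E_0(0)+\varepsilon)^2+\int_0^tE_0^2$.
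\end{proof}

\section{Proof of Theorem \ref{t2}}\label{s9}
Part (i) follows from \eqref{ext}, \eqref{g3} and Proposition \ref{low} with $e=0$ and $\varepsilon=0$. We turn to the other parts.

\subsection{The dyadic limit}
Let $\|\U_0\|_{\B^\sigma_q}\le R$, and put
\[
b_\lambda=c_\lambda(\U_0)+\lambda^{\sigma-N}\Lambda_\lambda .
\]
Admissibility says exactly that the second term lies in $\ell^q$. Also $b_{2\lambda}\lesssim b_\lambda\lesssim1+R$.

Choose $\U_{0,\lambda}=(\eta_{0,\lambda},v_{0,\lambda},\omega_\lambda)$ as in \eqref{near}. Choose $0<\kappa_\lambda\le\lambda^{-2N}$ with $\kappa_\lambda\|Dv_{0,\lambda}\|_{N,\alpha+1}^2\le1$. Let $(\U^\lambda,\Theta^\lambda)$ solve \eqref{kap} with $\kappa=\kappa_\lambda$, with these data, and with $\Theta^\lambda(0)=\Sigma(D\eta_{0,\lambda})$. By \eqref{tele}, this makes sense for large $\lambda$, and the $\omega_\lambda$ are uniformly bounded.

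\begin{lemma}\label{dy}
Let $M\ge m(U_0)+2$ and $T>0$. There is $\lambda_0=\lambda_0(M,T,R)$ such that $m(U^{\lambda_0}(0))\le M-1$ and the following holds. Suppose that $U^{\lambda_0}$ exists on $[0,T']\subset[0,T]$, with $m(U^{\lambda_0})\le M$. Then \eqref{lag} has a Lipschitz solution on $[0,T']$ with data $\U_0$. It satisfies $|m(U)-m(U^{\lambda_0})|\le\frac12$ and
\begin{equation}\label{env}
c_\lambda(\U(t))\lesssim\sum_{\mu\ge\lambda}(\lambda/\mu)^\sigma b_\mu\qquad(\lambda\ge\lambda_0).
\end{equation}
\end{lemma}
\begin{proof}
Consider a time interval starting at $0$ on which $U^\lambda$ and $U^{2\lambda}$ both satisfy $m\le M+1$. Proposition \ref{high} and \eqref{moser} give, for both solutions,
\begin{equation}\label{hi}
E+\sqrt\kappa\,\|v_t\|_{N,\alpha}\lesssim\lambda^{N-\sigma}b_\lambda .
\end{equation}
Apply Proposition \ref{low} with
\begin{gather*}
f=\kappa_\lambda Lv^\lambda_t-\kappa_{2\lambda}Lv^{2\lambda}_t+S_\lambda\big(G[\eta^\lambda]-G[\eta^{2\lambda}]\big),\\
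e=(S_\lambda-S_{2\lambda})G[\eta^{2\lambda}].
\end{gather*}
We may take $\varepsilon=C\lambda^{-\sigma}b_\lambda$. For $f$, this follows from \eqref{hi}, the bound $\sqrt{\kappa_\lambda}\le\lambda^{-N}$, \eqref{S1} and \eqref{g3}. For $e$ and $e_t$, it follows from \eqref{S2}, \eqref{g2} and \eqref{hi}. Hence
\begin{equation}\label{lo}
\|\U^{2\lambda}-\U^\lambda\|_0+\|\Theta^{2\lambda}-\Theta^\lambda\|_{0,\alpha+1}\lesssim\lambda^{-\sigma}b_\lambda .
\end{equation}
By Lemma \ref{emb},
\[
|U^{2\lambda}-U^\lambda|_*\lesssim\lambda^{\alpha+4-\sigma}(1+R).
\]
These bounds are summable because $\sigma>\alpha+4$. Take $\lambda_0$ so large that their sum over $\lambda\ge\lambda_0$ changes $m$ by at most $\frac12$. By \eqref{tele}, we may also assume that $m(U^\lambda(0))\le M-1$ for all $\lambda\ge\lambda_0$.

Suppose that $U^{\lambda_0},\dots,U^\lambda$ exist on $[0,T']$ with $m\le M+1$. As long as $m(U^{2\lambda})\le M+1$, the bounds above improve this to $m(U^{2\lambda})\le M+\frac12$, and they keep $E$ finite. By continuity, $U^{2\lambda}$ exists on all of $[0,T']$. By induction, so does every $U^\lambda$ with $\lambda\ge\lambda_0$.

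By \eqref{hi}, \eqref{lo} and interpolation, the sequence converges, uniformly in time, in $|\cdot|_*$ and in the norms of order $4$. We have $\kappa_\lambda Lv_t^\lambda\to0$, and $S_\lambda$ is the identity on $\{w\ge\lambda^{-2}\}$. So the limit solves \eqref{ext} with $\omega=\omega_0$. By Lemma \ref{con}, it solves \eqref{lag}.

The functions $F$, $Dv$ and $w^{1/2}DF$ are continuous on $[0,T']\times\bar\Omega$. By \eqref{lag}, so is $v_t$. In particular the solution is Lipschitz. Finally, \eqref{env} follows from \eqref{hi} and \eqref{lo}, on comparing $\U(t)$ with $\U^\lambda(t)$ in the definition of $c_\lambda$.
\end{proof}

\subsection{Time of existence and continuation}
Take $M=m(U_0)+2$ and $T=1$. As long as $m(U^{\lambda_0})\le M$, \eqref{hi} and \eqref{kap} bound $\|\U^{\lambda_0}\|_N$ and $\|\partial_t\U^{\lambda_0}\|_0$ by a constant $C(M,R)$. Lemma \ref{emb} with $\lambda=t^{-1/N}$ then gives
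\[
|U^{\lambda_0}(t)-U^{\lambda_0}(0)|_*\le C(M,R)\,t^{1-(\alpha+4)/N}.
\]
So $m(U^{\lambda_0})\le M$ up to a time depending only on $M$ and $R$. Lemma \ref{dy} gives a solution on this interval. It is bounded in $\B^\sigma_q$ by \eqref{env} and Young's inequality for sequences. This proves (ii).

Suppose that the lifespan $T^*$ is finite and that $m(U)\le M-2$ on $[0,T^*)$. Apply Lemma \ref{dy} with $T=T^*$. On any $[0,T']$ with $T'<T^*$ where $m(U^{\lambda_0})\le M$, the solution given by the lemma is $U$, by (i). Hence $m(U^{\lambda_0})\le M-1$ there. By continuity this holds on all of $[0,T^*)$, and so does \eqref{env}. Part (ii) then extends the solution beyond $T^*$, a contradiction. This proves (iii).

\subsection{Continuous dependence}
Let $q<\infty$. By \eqref{env}, the $\ell^q$ tails of $c_\lambda(\U(t))$ are small uniformly in $t$. They are also small uniformly along a sequence of data that converges in $\B^\sigma_q$, on the common interval given by (ii).

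Each single $c_\lambda$ is bounded by $\lambda^\sigma\|\cdot\|_0$. The solution is continuous in $t$ for $\|\cdot\|_0$, and by (i) it is continuous in the data for $\|\cdot\|_0$. This proves (iv) on the interval given by (ii). Finitely many repetitions reach any $T<T^*$. \qed

\medskip
If $\alpha\in\mathbb N$ and the data are smooth, then (iii) shows that the lifespan is the same for all $\sigma$. So the solution is smooth up to the boundary.

\section{Optimal regularity and Eulerian data}\label{s10}
\subsection{Proof of Theorem \ref{t3}}
Here $\alpha\notin\mathbb N$. Suppose that such a solution exists. Then $m(U)$ is bounded by \eqref{tele}.

The Piola identity gives $\Div((\cof F)^TG)=-4\pi w^\alpha$ and $J_t=\Div((\cof F)^Tv)=\cof F:Dv$. Differentiating $J_t$ and using \eqref{lag}, we find
\[
J_{tt}=\Div\big((\cof F)^T\D\Sigma(F)\big)-4\pi w^\alpha+(\cof F)_t:Dv .
\]
Integrating in time gives
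\begin{equation}\label{id}
4\pi Tw^\alpha=\int_0^T\big(\Div\Psi_1(x,F,wDF)+\Psi_2(F,Dv)\big)\,dt-\Psi_3(F,Dv)\Big|_0^T ,
\end{equation}
where the $\Psi_i$ are smooth functions of bounded arguments.

Fix a nonzero $\zeta\in C_c^\infty(1,2)$ with $\zeta\ge0$. For large $\lambda$ define, in the collar,
\[
\ell(f)=\lambda^2\iint f(x',y)\,\zeta^{(N-2)}(\lambda^2y)\,dx'\,dy .
\]
Since $\alpha$ is not an integer, integration by parts gives $|\ell(w^\alpha)|=c\lambda^{-2\alpha}$ with $c>0$. Integration by parts and the Cauchy--Schwarz inequality also give
\begin{align*}
|\ell(f)|&\lesssim\lambda^{\alpha+2}\min\big(\|f\|_{0,\alpha+1},\ \lambda^{2-N}\|f\|_{N-2,\alpha+1}\big),\\
|\ell(\Div W)|&\lesssim\lambda^{\alpha+3}\min\big(\|W\|_{0,\alpha},\ \lambda^{1-N}\|W\|_{N-1,\alpha}\big).
\end{align*}

At each time, choose $\U_\lambda$ as in \eqref{near}. By \eqref{tele}, \eqref{shift} and \eqref{moser}, we have for $i=2,3$
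\begin{align*}
\|\Psi_1(U)-\Psi_1(U_\lambda)\|_{0,\alpha}+\|\Psi_i(U)-\Psi_i(U_\lambda)\|_{0,\alpha+1}&\lesssim\lambda^{1-\sigma}\bar c_\lambda,\\
\|\Psi_1(U_\lambda)\|_{N-1,\alpha}+\|\Psi_i(U_\lambda)\|_{N-2,\alpha+1}&\lesssim\lambda^{N-\sigma}\bar c_\lambda .
\end{align*}
So $\ell(\Div\Psi_1)$, $\ell(\Psi_2)$ and $\ell(\Psi_3)$ are all $O(\lambda^{\alpha+4-\sigma}\bar c_\lambda)$. Applying $\ell$ to \eqref{id}, we conclude that
\[
\lambda^{\sigma-3\alpha-4}\lesssim\bar c_\lambda(0)+\bar c_\lambda(T)+\int_0^T\bar c_\lambda(t)\,dt .
\]
The right side is bounded as $\lambda\to\infty$, which excludes $\sigma>3\alpha+4$. If $q<\infty$, it tends to zero by dominated convergence, which also excludes $\sigma=3\alpha+4$. \qed

\subsection{Proof of Theorem \ref{t1}}
\textbf{Step 1. The choice of $\eta_0$ and $w$.} Take $\Omega=\Omega(0)$. If $\rho_0^{\gamma-1}$ is smooth, we may take it as $w$, with $\eta_0$ the identity.

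In general, use collar coordinates $(x',y)$ for a smooth defining function, with $dx=k\,dx'dy$. Near the boundary,
\[
\rho_0k=y^\alpha(p_1+y^{\alpha+1}p_2),\qquad 0<p_1\in C^\infty,\quad p_2\in\mathcal A .
\]
We define $\xi(x',y)$ by
\begin{equation}\label{xi}
\int_0^{y(1+\xi)}(\rho_0k)(x',s)\,ds=\int_0^ys^\alpha p_1(x',s)\,ds .
\end{equation}
This equation has the form $\xi\,\mathfrak a(x',y,\xi)=y^{\alpha+1}p_3$, where $p_3\in\mathcal A$ and
\[
\mathfrak a=y^{-\alpha}\int_0^1(\rho_0k)(x',y(1+\tau\xi))\,d\tau .
\]
For $|\xi|\le\frac12$ and small $y$, both $\mathfrak a$ and $\partial_\xi(\xi\mathfrak a)$ are bounded below, and $\mathfrak a$ has bounded derivatives of all orders in $(x',\log y,\xi)$. The implicit function theorem gives $\xi\in\mathcal A$. The equation itself then gives $\xi\in y^{\alpha+1}\mathcal A$.

Cut $\xi$ off outside a thin collar, and put $\eta_0(x',y)=(x',y(1+\xi))$. This map is $C^1$ close to the identity, so it is a diffeomorphism of $\bar\Omega$. It belongs to $\mathcal S^{\alpha+2}$.

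Define $w$ by $w^\alpha=(\rho_0\circ\eta_0)\det D\eta_0$. Differentiating \eqref{xi} gives $w=y(p_1/k)^{1/\alpha}$ near the boundary. So $w$ is a smooth defining function. Moreover $v_0=u_0\circ\eta_0\in\mathcal S^{\alpha+2}$, and hence $\omega_0\in\mathcal S^{\alpha+1}$.

\textbf{Step 2. The data lie in $\B^{3\alpha+4}_\infty$.} For $f\in w^b\mathcal A$ put $f_\lambda=\chi(\lambda^2w)f$. Then $|Xf_\lambda|\lesssim w^{b-j(X)}$. If $N>2b+a+1$, it follows that
\[
\|f-f_\lambda\|_{0,a}+\lambda^{-N}\|f_\lambda\|_{N,a}\lesssim\lambda^{-(2b+a+1)} .
\]
The gradient $Df_\lambda$ approximates $Df$ in the same way, with $b-1$ in place of $b$.

Apply this to the non-smooth parts of the data. For $\eta_0$ and $v_0$ we have $(b,a)=(\alpha+2,\alpha)$, and the exponent is $3\alpha+5$. For $D\eta_0$ and $\omega_0$ we have $(b,a)=(\alpha+1,\alpha+1)$, and the exponent is $3\alpha+4$. Hence $\U_0\in\B^{3\alpha+4}_\infty$, and Theorem \ref{t2} applies.

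\textbf{Step 3. Return to Eulerian variables.} The functions $\eta$, $v$ and $\rho^{\gamma-1}\circ\eta=wJ^{-1/\alpha}$ are $C^1$ on $[0,T]\times\bar\Omega$. On $\partial\Omega$ the gradient of the last one is $J^{-1/\alpha}\nabla w\ne0$. This gives the required solution of \eqref{ep}, with \eqref{pv}.

Conversely, take any solution with bounded density and Lipschitz velocity. Its flow, composed with $\eta_0$, is a Lipschitz solution of \eqref{lag} with the same data. Uniqueness follows from Theorem \ref{t2}(i). \qed

\medskip
We finally check that a Lane--Emden star of finite radius $r_0$ belongs to the class of Theorem \ref{t1}. The function $H=\rho^{\gamma-1}$ is smooth in the open ball and solves $(rH)''=-c\,rH^\alpha$, with $H(r_0)=0>H'(r_0)$. Let $y=r_0-r$, and suppose that $H/y$ has $k$ bounded derivatives $y\partial_y$. Integrating the equation twice gives $rH=c_1y+y^{\alpha+2}p$, where $p$ has $k+2$ such derivatives. By induction $p\in\mathcal A$, so $H\in\mathcal S^{\alpha+2}$.

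\begin{thebibliography}{99}
\bibitem{CL} G. Chen, Z. Lin, Collapse of white dwarfs above the Chandrasekhar mass, arXiv:2609.34075.
\bibitem{CS} D. Coutand, S. Shkoller, Well-posedness in smooth function spaces for the moving-boundary three-dimensional compressible Euler equations in physical vacuum, Arch. Ration. Mech. Anal. 206 (2012), 515--616.
\bibitem{GL} X. Gu, Z. Lei, Local well-posedness of the three dimensional compressible Euler--Poisson equations with physical vacuum, J. Math. Pures Appl. 105 (2016); arXiv:1405.4612.
\bibitem{HJ} M. Had\v zi\'c, J. Jang, A class of global solutions to the Euler--Poisson system, Comm. Math. Phys. 370 (2019); arXiv:1712.00124.
\bibitem{IT} M. Ifrim, D. Tataru, The compressible Euler equations in a physical vacuum: a comprehensive Eulerian approach, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 41 (2024), 405--495.
\bibitem{J} J. Jang, Nonlinear instability theory of Lane--Emden stars, Comm. Pure Appl. Math. 67 (2014); arXiv:1211.2463.
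\bibitem{JM} J. Jang, N. Masmoudi, Well-posedness of compressible Euler equations in a physical vacuum, Comm. Pure Appl. Math. 68 (2015), 61--111.
\bibitem{K} A. Kufner, Weighted Sobolev Spaces, Wiley, 1985.
\bibitem{LXZ} T. Luo, Z. Xin, H. Zeng, Well-posedness for the motion of physical vacuum of the three-dimensional compressible Euler equations with or without self-gravitation, Arch. Ration. Mech. Anal. 213 (2014); arXiv:1402.3640.
\bibitem{M} T. Makino, On spherically symmetric motions of a gaseous star governed by the Euler--Poisson equations, arXiv:1210.5769.
\end{thebibliography}
\end{document}
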